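\documentclass[12pt]{article}
\usepackage{amsthm,amsmath,amssymb,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmMain}{Theorem \ref{th:main}}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\KK}{\mathbb K}
\newcommand{\EE}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\df}{\operatorname{def}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\cen}{\operatorname{cen}}
\newcommand{\parag}[1]{\vspace{2mm}\noindent{\bf #1} }

\begin{document}
\title{Pinned distances in the complex plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every set of $n$ points in $\CC^2$ that does not lie on a line of slope $\pm i$ contains a single point with at least $n\exp(-O(\sqrt{\log n}))$ distinct complex distances to the others. If no two of the points span a line of slope $\pm i$, and in particular for points in $\RR^2$, the bound improves to $n\exp(-O((\log\log n)^2))$.
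\end{abstract}

\section{Introduction}
Erd\H os \cite{Erd46} asked for the smallest number of distances spanned by $n$ points in the plane, and observed that a square grid spans $O(n/\sqrt{\log n})$. Guth and Katz \cite{GK15} proved the lower bound $\Omega(n/\log n)$. Sheffer and Zahl \cite{SZ} carried the question to $\CC^2$, with the squared distance $\Delta(p,q)=(p_1-q_1)^2+(p_2-q_2)^2$. A line of slope $\pm i$ is called \emph{isotropic}. Since $\Delta$ vanishes along such a line, this case has to be excluded.

\begin{theorem}[Sheffer and Zahl]\label{th:SZ}
For each $\eps>0$, any $n$ points in $\CC^2$ that do not lie on one isotropic line span $\Omega_\eps(n^{1-\eps})$ distances.
\end{theorem}

Pham, Shen, Tran, and Xue \cite{PSTX} recently raised this bound to $\Omega(n/\log n)$, which matches the real case.

Erd\H os also made the stronger conjecture that the distances can all be measured from one point, called the \emph{pin}. For $p\in P$, write
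\[ \Delta_p(P)=\{\Delta(p,q)\colon q\in P\}\setminus\{0\}. \]
The proofs in \cite{GK15,PSTX,SZ} pool the distances from all pins and do not address this problem. In $\RR^2$, Solymosi and T\'oth \cite{ST01} found a pin with $\Omega(n^{6/7})$ distances, and Katz and Tardos \cite{KT04} improved the exponent to $0.864$. A recent manuscript of OpenAI \cite{OAI} obtains $n^{1-\eps}$ in $\RR^2$, by a limiting argument that gives no rate. Over general fields, the exponent $2/3$ is proved in \cite{MPPRS}.

In this paper we prove the pinned form of Theorem \ref{th:SZ}, with an explicit loss in place of $n^\eps$.

\begin{theorem}[Pinned distances in $\CC^2$]\label{th:main}
There is a constant $C$ with the following property. Let $P$ be a set of $n\ge3$ points in $\CC^2$, not all on one isotropic line and with at most $M$ on any isotropic line. Then some $p\in P$ satisfies
\[ |\Delta_p(P)|\ge n\exp\big(-C\sqrt{\log M}-C(\log\log n)^2\big). \]
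\end{theorem}

\begin{corollary}\label{co:main}
There is a constant $C$ such that the following hold for all $n\ge 3$.
\begin{enumerate}[label=(\alph*),noitemsep]
\item If $P\subset\CC^2$ has $n$ points, not all on one isotropic line, then $|\Delta_p(P)|\ge n\exp(-C\sqrt{\log n})$ for some $p\in P$.
\item If $P\subset\RR^2$ has $n$ points, then $|\Delta_p(P)|\ge n\exp(-C(\log\log n)^2)$ for all but $O(n\exp(-(\log\log n)^2))$ points $p\in P$.
\item If $X\subset\CC$ has $n$ elements, then there are $a,b\in X$ with
\[ |\{(s-a)^2+(t-b)^2\colon s,t\in X\}|\ge n^2\exp(-C\sqrt{\log n}). \]
\end{enumerate}
\end{corollary}
Part (a) is the case $M=n$, and part (c) is part (a) for $X\times X$. For part (b), note that an isotropic line has at most one real point, and apply the theorem with $M=1$ to the set of exceptional pins.

These bounds fall short of the conjectured order $n/\sqrt{\log n}$, and we do not reach $n/(\log n)^{O(1)}$ for a single pin. For the total number of distances, the bound of \cite{PSTX} remains stronger than the one implied by Theorem \ref{th:main}.

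\subsection{From pinned distances to large classes}
From now on we describe a point $p$ by $x_p=p_1+ip_2$ and $y_p=p_1-ip_2$. Then
\[ \Delta(a,b)=(x_a-x_b)(y_a-y_b), \]
and the isotropic lines are the horizontal and vertical lines. An ordered pair $(a,b)$ is \emph{proper} if $\Delta(a,b)\ne0$. Let $N(Q)$ be the number of proper pairs in $Q$. A \emph{circle} with center $a$ is a set on which $\Delta(a,\cdot)$ is a nonzero constant. It meets each line at most twice, and each isotropic line at most once.

A \emph{$B$-system} on a finite set $P_0$ consists, for each pin $a\in P_0$, of a partition of $\{b\in P_0\colon (a,b)\text{ proper}\}$ into \emph{classes}. Each class must lie on a circle with center $a$ and have at most $e^B$ points. Let $F(a,b)$ be the class of $b$ with pin $a$. For $Q\subset P_0$ with $N(Q)>0$, the \emph{defect} $\df(Q)$ is the average of
\[ \min\{B/2,\ B-\log|F(a,b)\cap Q|\} \]
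over the proper pairs in $Q$. If every pin has few distances, then there is a system with small defect. Our first proposition forbids this for small sets. The second shrinks a large set while increasing its defect only slightly. Both hold with absolute constants $\delta>0$ and $C$.

\begin{proposition}\label{prop:A}
If $N(P_0)>0$ and $B\ge C\sqrt{\log N(P_0)}$, then every $B$-system on $P_0$ has $\df(P_0)>\delta B$.
\end{proposition}

\begin{proposition}\label{prop:B}
Let $L\ge3$, $\ell=\log L$, and $B\ge C\ell$. Let $P_0$ have at most $M$ points on any isotropic line, and suppose that
\[ C(\log M+\ell B)\le\log N(P_0)\le L. \]
If a $B$-system has $\df(P_0)\le\delta B$, then there is $Q\subset P_0$ with $0<N(Q)\le N(P_0)^{1/2}$ and $\df(Q)\le\df(P_0)+C\ell$.
\end{proposition}

\subsection{Discs, heights, and isosceles triangles}
Our framework comes from \cite{OAI}. One moves the points into a number field and groups them into discs at every absolute value. By the product formula, all pairs of points lie in the same total weight of discs. Three further ideas are taken from \cite{OAI}:
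\begin{itemize}[noitemsep]
\item an extremal configuration is compared with its intersections with discs;
\item large subsets are equidistributed, unless much of the weight lies on discs with few points (compare \cite{FRL06});
\item the second coordinate controls a class that the first splits unevenly.
\end{itemize}
We make this scheme quantitative by tracking the logarithm of the class size, and we replace its limiting arguments by a direct argument at one absolute value. This proves Proposition \ref{prop:A}.

Proposition \ref{prop:B} needs a new ingredient. Two points $b,b'$ in a class with pin $a$ form the base of an isosceles triangle. The loss from passing to a disc is governed by the height of the rotation $\theta$ that takes $b$ to $b'$. A zero of $1-\theta$ forces $b$ and $b'$ to be close in \emph{both} coordinates. The determinant method \cite{BP89,HB02}, used in the spirit of \cite{HV09}, shows that the edges of a dense graph are rarely close in both coordinates, unless they lie on curves of low degree. The Szemer\'edi--Trotter theorem disposes of those curves. Bases with very many apexes need not form a dense graph, and we handle them with a penalty term.

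\subsection{Structure of the paper}
Section \ref{sec:prelim} collects our tools. In Section \ref{sec:ext} we pass to an extremal subset, and in Section \ref{sec:heights} we study its heights. Sections \ref{sec:A} and \ref{sec:B} prove the two propositions, and Section \ref{sec:main} deduces Theorem \ref{th:main}.

\section{Preliminaries}\label{sec:prelim}
\subsection{Discs and the product formula}
Let $\KK$ be a number field containing $i$. We normalize its absolute values $|\cdot|_v$ so that each archimedean one is the usual modulus under a complex embedding. There are weights $w_v>0$, whose archimedean members sum to $1$, such that $\sum_vw_v\log|z|_v=0$ for all $z\in\KK^\times$; see \cite[Chapter 1]{BG06}. The height $h(z)=\sum_vw_v\log^+|z|_v$ satisfies $h(z)=h(1/z)$ and $h(z)\le h(1-z)+\log2$. Set $\eps_v=1$ if $v$ is archimedean, and $\eps_v=0$ otherwise.

We define a measure $\omega_{v,r}$ on the closed discs of radius $r$. For non-archimedean $v$ it is counting measure. For archimedean $v$ it is Lebesgue measure on the center, divided by the area of the disc. In both cases the discs through a given point have measure $1$, and those through $z$ and $z'$ have measure $\kappa_v(|z-z'|_v/r)$. For non-archimedean $v$ we have $\kappa_v=\one_{[0,1]}$. For archimedean $v$ the function $\kappa_v$ is nonincreasing, vanishes on $[2,\infty)$, and satisfies $\kappa_v(t)\ge1-t$. We often use the following observation.
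\begin{enumerate}[label=($*$)]
\item Given a disc of radius $r$, the discs of radius $re^{\eps_v}$ that contain it have measure at least $1/4$. They lie in the concentric disc of radius $re^{2\eps_v}$.
\end{enumerate}

Let $P\subset\KK^2$ be finite. An \emph{$x$-disc} $S$ stands for the set of points of $P$ whose $x$-coordinate lies in $S$, and similarly for $y$-discs. We write $\int dS$ for $\sum_vw_v\iint d\omega_{v,r}\,dr/r$, summed over both coordinates unless we say otherwise. An integral \emph{at $v$} omits the sum over $v$ and the weight $w_v$.

\begin{lemma}\label{le:PF}
Let $\sigma$ be a signed measure of total mass zero on the pairs in $P$ with distinct $x$-coordinates. Then $\int\sigma(S\times S)\,dS=0$, where the integral is over $x$-discs. The same holds for $y$.
\end{lemma}
\begin{proof}
The integrand vanishes unless $S$ contains two distinct coordinates and misses a point of $P$. Such discs have finite measure. For $t,t'>0$ we have $\int_0^\infty(\kappa_v(t/r)-\kappa_v(t'/r))\,dr/r=\log(t'/t)$. The claim now follows from the product formula.
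\end{proof}

\subsection{Lines, curves, and reflections}
\begin{theorem}[Complex Szemer\'edi--Trotter \cite{Toth15,Zahl15}]\label{th:ST}
For $k\ge2$, the number of lines that contain at least $k$ out of $n$ points in $\CC^2$ is $O(n^2/k^3+n/k)$.
\end{theorem}

The \emph{bisector} of a proper pair $(b,b')$ is the set of $a$ with $\Delta(a,b)=\Delta(a,b')$. It is the non-isotropic line through $(x_b,y_{b'})$ and $(x_{b'},y_b)$. If its equation is $y=\alpha x+\beta$, then the \emph{reflection} $(x,y)\mapsto((y-\beta)/\alpha,\alpha x+\beta)$ exchanges $b$ and $b'$. A proper pair on a curve $\Gamma$ is \emph{symmetric} if its reflection preserves $\Gamma$.

\begin{lemma}\label{le:refl}
Let $\Gamma\subset\CC^2$ be an irreducible curve of degree $d$.
\begin{enumerate}[label=(\alph*),noitemsep]
\item A line is the bisector of at most $d^2$ non-symmetric pairs on $\Gamma$.
\item For all but at most one point $a$, the following holds. If $b\in\Gamma$ lies on a circle with center $a$, then this circle contains at most one $b'$ for which $(b,b')$ is symmetric.
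\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) is B\'ezout's inequality for $\Gamma$ and its reflection. Part (b) is clear if $\Gamma$ is a line. In general, if it fails at $a$, then $\Gamma$ is preserved by two reflections through $a$, and thus by a nontrivial rotation about $a$. The commutator of nontrivial rotations about distinct points is a nonzero translation. An irreducible curve that is preserved by such a translation is a line.
\end{proof}

\subsection{Decomposing a weighted graph}
The next lemma is a standard regularization in the style of \cite{ES70}. We write $\|\nu\|$ for the total mass of a measure $\nu$.

\begin{lemma}\label{le:pieces}
Let $J\ge2$ and $\rho>0$. Let $\nu$ be a measure on a finite set $P_1\times P_2$ that gives each pair mass at most $w$. Then $\nu$ is a sum of \emph{pieces} and a remainder of mass at most $\rho w|P_1||P_2|$. Each piece $\nu'$ is supported on a set $Q_1\times Q_2$, and the uniform probability measures $\mu_j$ on $Q_j$ satisfy the following.
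\begin{enumerate}[label=(\roman*),noitemsep]
\item $|Q_j|\ge\rho^J|P_j|$.
\item For every set $S$ we have $\nu'(S\times S)\le\|\nu'\|\min\{Y^{1-1/J},Y/\rho\}$, where $Y=\mu_1(S)\mu_2(S)$.
\item The $j$-th marginal of $\nu'$ is at least $\|\nu'\|\mu_j/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
While $\|\nu\|>\rho w|P_1||P_2|$, choose $Q_1,Q_2$ that maximize $\nu(Q_1\times Q_2)/(|Q_1||Q_2|)^{1-1/J}$, and remove the restriction $\nu'$ of $\nu$ to $Q_1\times Q_2$. Comparing with $P_1\times P_2$ gives
\[ 1\ge\frac{\|\nu'\|}{w|Q_1||Q_2|}\ge\rho\Big(\frac{|P_1||P_2|}{|Q_1||Q_2|}\Big)^{1/J}. \]
This yields (i) and the second bound in (ii). Comparing with $(Q_1\cap S)\times(Q_2\cap S)$ yields the first bound in (ii). Deleting one point of $Q_j$ yields (iii).
\end{proof}

\section{Extremal sets}\label{sec:ext}
The two propositions share the first half of their proof. We refer to their hypotheses as \emph{Setting A} and \emph{Setting B}. In both settings we assume that $\df(P_0)\le\delta B$, and we write $N_0=N(P_0)$.

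We choose small constants $c,\delta$ and then large constants $C_1,C_2,C$, in this order. Implicit constants may depend on $c,\delta,C_1$, but not on $C_2$ or $C$. Taking $C$ large forces $B$ to be large.

Consider the $\overline{\mathbb Q}$-algebra generated by the coordinates and by the inverses of all nonzero differences $x_p-x_q$ and $y_p-y_q$. By the Nullstellensatz it has a homomorphism to $\overline{\mathbb Q}$. This map preserves all equalities between distances, and it preserves which points share a coordinate. We may thus assume that $P_0\subset\KK^2$ for a number field $\KK$.

In Setting B, put
\[ A=C_2\ell,\qquad J=C_1\ell,\qquad m=N_0^{1/(10^4J)}. \]
A pair of distinct points is \emph{heavy in $Q$} if it lies in a common class for at least $m$ pins of $Q$. Let $\phi_Q(F)$ be the proportion of pairs in $(F\cap Q)^2$ that are heavy in $Q$. In Setting A, put $A=\delta B$ and $L=1$, and declare no pair heavy. With $F=F(a,b)$, define
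\[ \psi_Q(a,b)=\min\big\{B/2,\ B-\log|F\cap Q|+\log(1+L\phi_Q(F))\big\}, \]
and let $\Psi(Q)$ be the average of $\psi_Q$ over the proper pairs in $Q$.

Set $\gamma=A/\log N_0$. Among the subsets of $P_0$ that contain a proper pair, let $P$ minimize $\Psi(P)+\gamma\log N(P)$. Then $\df(P)\le\Psi(P)\le\Psi(P_0)+A\le3\delta B$. In Setting B we also get $\df(P)\le\df(P_0)+(C_2+2)\ell$, so Proposition \ref{prop:B} holds unless $N(P)>N_0^{1/2}$. We assume this inequality in Setting B. \emph{In both settings, our goal is now a contradiction.}

From now on we restrict all classes to $P$ and drop the subscript $P$. Put $n=|P|$ and $N=N(P)$. Let $\mu$ and $\lambda_F$ be the uniform probability measures on $P$ and on a class $F$. Let $\pi$ be the uniform probability measure on the proper pairs, and write $\pi(S)$ for $\pi(S\times S)$. By minimality, every $S\subset P$ satisfies
\begin{equation}\label{eq:ext}
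\EE_\pi\big[\one_S(a)\one_S(b)(\psi_S(a,b)-\Psi(P))\big]\ge\gamma\,\pi(S)\log\frac1{\pi(S)}.
\end{equation}

Call a class, and each of its pairs $(a,b)$, \emph{good} if $\psi(a,b)<B/2$. A good class has more than $e^{B/2}$ points. Let $a,b\in S$ and $F=F(a,b)$. If $F$ is not good, then $\psi_S(a,b)\le\psi(a,b)$. If $F$ is good, let $\chi$ be the proportion of its heavy pairs that lie in $S$. Since $\phi_S(F)\le\phi(F)\chi/\lambda_F(S)^2$, we have
\begin{equation}\label{eq:change}
\psi_S(a,b)-\psi(a,b)\le3\log\frac1{\lambda_F(S)}+\log\frac{1+L\phi(F)\chi}{1+L\phi(F)}.
\end{equation}
The last term is never positive.

\begin{lemma}\label{le:reg}
Each isotropic line contains at most $3e^{-B/2}n$ points of $P$. For each $p\in P$, all but $20\delta n$ points $q\in P$ make both $(p,q)$ and $(q,p)$ good.
\end{lemma}
\begin{proof}
Let $X\subset P$, and apply \eqref{eq:ext} and \eqref{eq:change} to $S=P\setminus X$. Since $|F\cap S|\log(|F|/|F\cap S|)\le|F\cap X|$, the average of $\psi$ over the proper pairs that meet $X$ is at most $\Psi(P)+3\le4\delta B$. Hence a proportion of at most $8\delta$ of these pairs is not good.

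Let $X$ be the part of $P$ on an isotropic line. Half of the proper pairs that meet $X$ have their second point in $X$, and this half has at least $(n-|X|)(|X|-1)$ members. At least two thirds of them are good. On the other hand, a pin has at most $e^{-B/2}n$ good classes, and each meets $X$ at most once. Thus $|X|-1\le\frac32e^{-B/2}n$. As $n\ge e^{B/2}$, the first claim follows. For the second, take $X=\{p\}$.
\end{proof}

In particular, $N\ge n^2/2$. The symbols $\EE$ and $\Pr$ will refer to the following random triple: choose $(a,b)$ according to $\pi$, put $F=F(a,b)$, and choose $b'\in F$ uniformly. Each of $a,b,b'$ has law at most $2\mu$. Given $a$ and $F$, the points $b,b'$ are independent with law $\lambda_F$.

In Setting B we have $n\ge N_0^{1/4}$, and the hypotheses give
\begin{equation}\label{eq:sizes}
M\le n^{1/100},\qquad m^J\le n^{1/2500},\qquad e^B\le m^{1/10},\qquad L^{10^4}\le e^{B/10}.
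\end{equation}

\section{Heights on an extremal set}\label{sec:heights}
\subsection{Normalization}
For each $v$, choose an $x$-disc of least radius with $\mu$-mass at least $c$. Denote its center by $o^x_v$ and its radius by $r^x_v>0$. The \emph{level} of an $x$-disc of radius $r$ is $\log(r/r_v^x)$. Make the same definitions for $y$. A disc is \emph{small} if its level is negative, and \emph{large} otherwise. Small discs have mass less than $c$. Define
\[ \xi_v(p,q)=\log\frac{|x_p-x_q|_v}{r_v^x},\qquad \zeta_v(p,q)=\log\frac{|y_p-y_q|_v}{r_v^y}, \]
\[ u_v(p)=\log^+\frac{|x_p-o^x_v|_v}{r_v^x}+\log^+\frac{|y_p-o^y_v|_v}{r_v^y}+\eps_v. \]
Both $\xi_v(p,q)$ and $\zeta_v(p,q)$ are at most $u_v(p)+u_v(q)$. For all but finitely many $v$, both radii are $1$ and $u_v=0$. Put
\[ u(p)=\sum_vw_vu_v(p),\qquad R^x=\sum_vw_v\log r_v^x,\qquad R^y=\sum_vw_v\log r_v^y, \]
\[ U=\int u\,d\mu\ge1,\qquad R=R^x+R^y,\qquad W=U+\max\{R,0\}. \]
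The properties of $\kappa_v$ give
\begin{equation}\label{eq:large}
\int_{S\text{ large}}\one[p\in S,\ q\notin S]\,dS=O(u(p)+u(q)).
\end{equation}
If $x_p\ne x_q$, then the small $x$-discs at $v$ through $p$ and $q$ have measure $\max\{-\xi_v(p,q),0\}+O(\eps_v)$. By the product formula,
\begin{equation}\label{eq:small}
\int_{S\text{ a small $x$-disc}}\one[p,q\in S]\,dS=R^x+O(u(p)+u(q)),
\end{equation}
and likewise for $y$. Averaging shows that $R^x,R^y\ge-O(U)$, so both are $O(W)$ in absolute value. Let $K(p,q)$ be the measure of all small discs through $p$ and $q$. For a proper pair, $K(p,q)=R+O(u(p)+u(q))$.

Let $F$ be a class with pin $a$. The number $d_v(F)=\xi_v(a,b)+\zeta_v(a,b)$ is the same for all $b\in F$, and $\sum_vw_vd_v(F)=-R$. Once $a$ and $v$ are fixed, we write $\lambda^x(t)=\lambda\{p\colon\xi_v(a,p)\le t\}$ for a measure $\lambda$, and we define $\lambda^y(t)$ similarly. Then
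\begin{equation}\label{eq:circle}
\lambda_F^x(t)+\lambda_F^y(t')\ \begin{cases}\ge1&\text{if }t+t'\ge d_v(F),\\ \le1&\text{if }t+t'<d_v(F).\end{cases}
\end{equation}

\subsection{Equidistribution}
A probability measure on $P$ is \emph{$\vartheta$-diffuse} if every isotropic line has mass at most $\vartheta^3$. Put $\eta=e^{-B/10}$ in Setting A and $\eta=n^{-1/100}$ in Setting B. In both settings $\mu$ is $\eta$-diffuse. For $\eta\le\vartheta\le c$, define
\[ T_\vartheta=\vartheta W+\int_{\mu(S)<\vartheta}\pi(S)\,dS. \]
Let $\lambda$ be $\vartheta$-diffuse, and let $S$ be an $x$-disc. Set
\[ e_\lambda(S)=\begin{cases}(\lambda(S)-\mu(S))^2&\text{if }\mu(S)\ge\vartheta,\\ (\lambda\times\lambda)\{(p,q)\in S^2\colon x_p\ne x_q\}&\text{if }\mu(S)<\vartheta,\end{cases} \]
and make the same definition for $y$-discs. Every disc satisfies
\begin{equation}\label{eq:e}
(\lambda(S)-\mu(S))^2\le e_\lambda(S)+\vartheta(\lambda(S)+\mu(S)).
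\end{equation}
Unless we say otherwise, $\vartheta=\eta$, and we write $T=T_\eta$.

\begin{lemma}\label{le:equi}
Let $\lambda_j$ be $\vartheta$-diffuse, and let $t_j\ge0$ satisfy $\sum_jt_j\lambda_j=O(\mu)$ pointwise. Then $\sum_jt_j\int e_{\lambda_j}(S)\,dS=O(T_\vartheta)$.
\end{lemma}
\begin{proof}
It suffices to treat $x$-discs. Fix $\lambda=\lambda_j$ and put $\sigma=\lambda-\mu$. Write $\sigma(z)$ for the mass of the line $x=z$, and let $\alpha=\sum_z\sigma(z)^2\le2\vartheta^3$. Restrict $\sigma\times\sigma$ to the pairs with distinct $x$-coordinates and add $\alpha\pi$. The resulting measure has total mass zero, so Lemma \ref{le:PF} gives
\[ \int\Big(\sigma(S)^2-\sum_{z\in S}\sigma(z)^2+\alpha\pi(S)\Big)dS=0. \]
If $\mu(S)>1/2$, then the integrand is at least $e_\lambda(S)-O(\vartheta(1-\mu(S)))$. If $\vartheta\le\mu(S)\le1/2$, then $\sum_{z\in S}\sigma(z)^2\le\vartheta^2\mu(S)(\lambda(S)+\mu(S))$, so the integrand is at least $e_\lambda(S)/2-O(\vartheta\mu(S)^2)$. By \eqref{eq:large} and \eqref{eq:small}, these two errors integrate to $O(\vartheta W)$. If $\mu(S)<\vartheta$, then the integrand is at least
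\[ e_\lambda(S)-2(\lambda\times\mu)\{(p,q)\in S^2\colon x_p\ne x_q\}. \]

After summing over $j$, we may replace $\lambda$ by $O(\mu)$ in the last term. Proper pairs then contribute $O(T_\vartheta)$. Any pair with $x_p\ne x_q$ contributes $O(W+u(p)+u(q))$, again by \eqref{eq:large} and \eqref{eq:small}. Each point forms an improper pair with at most $2\vartheta^3n$ points, so these pairs contribute $O(\vartheta W)$.
\end{proof}

\subsection{The large discs}
\begin{lemma}\label{le:U}
We have $U=O(T)$.
\end{lemma}
\begin{proof}
For $b\in P$, let $\lambda_b^*$ be the law of $b'$, given $b$ and given that $F$ is good. We first find an $\eta$-diffuse $\lambda_b\le2\lambda_b^*$ at total variation distance $O(e^{-B/2})$ from $\lambda_b^*$.

In Setting A we take $\lambda_b=\lambda_b^*$. In Setting B, at most $2n^{1/4}$ lines contain $n^{3/4}$ or more points of $P$, and at most $2n^{1/2}$ points lie on two of these lines. We condition further on the event that $b'\ne b$ and that the bisector of $(b,b')$ is not one of these lines. For all but $2n^{1/2}$ pins, this excludes at most two points of $F$. Each remaining $b'$ has mass $O(n^{-1/4})$, so $\lambda_b$ is $\eta$-diffuse by \eqref{eq:sizes}.

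By symmetry, the $\mu$-average of $\lambda_b$ is $O(\mu)$. Let $E_v$ be the $\mu$-average of $\int e_{\lambda_b}(S)\,dS$ at $v$. Lemma \ref{le:equi} gives $\sum_vw_vE_v=O(T)$. It therefore suffices to fix $v$ and prove that
\[ s:=\int u_v\,d\mu=O(E_v). \]
We drop the subscript $v$ from $u_v,\xi_v,\zeta_v,d_v$ for the rest of the proof, and assume that $s>0$. If $v$ is archimedean, then a disc of level $t\ge0$ is covered by at most $100e^{2t}$ small discs. Since $c$ is small, it follows that $s\ge1000\eps_v$.

\parag{Case 1: the points with $u\ge10^4s$ contribute at least $s/2$ to $s$.}
Let $b$ be such a point, and write $u=u(b)$. In one coordinate, say $x$, we have $\log(|x_b-o_v^x|_v/r_v^x)\ge u/3$. At least $85\%$ of the pins $a$ for which $(a,b)$ is good satisfy $u(a)\le10s$ and $\zeta(a,b)\ge-\eps_v$. For these pins $d(F)\ge u/4$. Thus every point of $F$ lies, in some coordinate, outside the disc of level $u/10$ centered at $o_v$. For one of the two coordinates, $\lambda_b$ therefore gives this disc mass at most $2/3$.

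For $100s\le t\le u/20$, the concentric disc of level $t$ has $\mu$-mass at least $0.99$. By ($*$), the integral of $e_{\lambda_b}$ at $v$ is $\Omega(u)$. Averaging over $b$ gives $E_v=\Omega(s)$.

\parag{Case 2: the points with $u<10^4s$ contribute at least $s/2$.}
Now the points with $s/4\le u<10^4s$ have mass at least $1/40000$. Exchanging the coordinates if necessary, the set $X$ of those points with $\log(|x_q-o^x_v|_v/r^x_v)\ge s/10$ has mass at least $1/80000$. The set $X_0$ of points with $|x_p-o_v^x|_v\le r_v^x$ and $u(p)\le2s/c$ has mass at least $c/2$.

Consider the triples $(a,b,q)\in X_0\times X_0\times X$ in which all six ordered pairs are good and $\zeta(a,q),\zeta(b,q)\ge-\eps_v$. By Lemma \ref{le:reg} they have $\mu^3$-mass $\Omega(1)$. By the triangle inequality, we may exchange $a$ and $b$ so that $\zeta(a,b)\le\zeta(a,q)+\eps_v$. Put $g=s/100$, $F=F(a,b)$, $F'=F(a,q)$, and $d=d(F')$. Since $\xi(a,b)\le\eps_v$ and $\xi(a,q)\ge10g-\eps_v$, we have $d(F)\le d-8g$. Also $|d|=O(s)$. By \eqref{eq:circle},
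\[ \lambda_F^x(t)+\lambda_F^y(d-8g-t)\ge1\ge\lambda_{F'}^x(t+4g)+\lambda_{F'}^y(d-5g-t). \]

By ($*$) we may replace each of these four measures by $\mu$. This shifts the level by at most $2\eps_v\le g$, and the error is at most $4\int_{S\ni a}|\lambda(S)-\mu(S)|\,d\omega$ at a nearby level, where $\lambda$ is $\lambda_F$ or $\lambda_{F'}$. Since $\mu^y(d-7g-t)\le\mu^y(d-6g-t)$, the sum of the four errors is at least $\mu^x(t+3g)-\mu^x(t+g)$.

We have $\mu^x(t)\le c$ for $t<0$ and $\mu^x(t)\ge1/2$ for $t\ge3s$. The last difference thus has integral at least $g/2$ over $-4g\le t\le3s$. All the discs used belong to a fixed family $\mathcal R$ of discs at $v$, given by a range of levels of length $O(s)$. Cauchy--Schwarz and averaging over the triples give
\[ s=O\Big(\int_{\mathcal R}\EE\big[\one_{\rm good}(\lambda_F(S)-\mu(S))^2\big]\,dS\Big). \]

The integrand equals $\EE[\one_{\rm good}(\one_S(b)-\mu(S))(\one_S(b')-\mu(S))]$. Conditioning on $b$ bounds it by
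\[ O\Big(\mu(S)^{1/2}\Big(\int(\lambda_b(S)-\mu(S))^2\,d\mu(b)\Big)^{1/2}+e^{-B/2}\mu(S)\Big). \]
Since $\int_{\mathcal R}\mu(S)\,dS=O(s)$, Cauchy--Schwarz and \eqref{eq:e} give $s=O(\sqrt{s(E_v+\eta s)}+e^{-B/2}s)$. As $B$ is large, $s=O(E_v)$.
\end{proof}

\subsection{The cost of passing to a disc}
For a class $F$ with pin $a$, put
\[ \cost(F)=\int_{S\ni a}\lambda_F(S)\log\frac1{\lambda_F(S)}\,dS. \]
A small disc at $v$ through $a$ is \emph{central} for $F$ if its level is at least $d_v(F)$. Let $\cen(F)$ be the contribution of the central discs to $\cost(F)$.

\begin{lemma}\label{le:cost}
Let $b\in F$.
\begin{enumerate}[label=(\alph*),noitemsep]
\item The central discs have measure at most $2R+O(u(a)+u(b))$.
\item The small non-central discs at $v$ through $a$ and $b$ have measure $O(u_v(a)+u_v(b))$.
\item For $\Lambda\ge2$ we have $\EE[\cost(F)-\cen(F)]=O(U\log\Lambda+W/\Lambda)$.
\end{enumerate}
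\end{lemma}
\begin{proof}
The measure in (a) is $2\sum_vw_v\max\{-d_v,0\}=2R+2\sum_vw_v\max\{d_v,0\}$. In (b), the level of an $x$-disc lies between $\xi_v(a,b)-\eps_v$ and $\xi_v(a,b)+\zeta_v(a,b)$, and $y$-discs are similar.

For (c), the large discs contribute $O(U)$, by \eqref{eq:large} and $\lambda\log(1/\lambda)\le1-\lambda$. Consider a small $x$-disc $S\ni a$ of level $t$. Put $\lambda=\lambda_F(S)$ and $g=\mu^x(t+\eps_v)$. Let $g'$ be $g$ minus the mass of the line $x=x_a$. We claim that
\begin{equation}\label{eq:ent}
\lambda\log(1/\lambda)\le4\lambda\log(\Lambda/g)+2g'/\Lambda.
\end{equation}
If $g\ge e^{-B/4}$, then $g\le2g'$ by Lemma \ref{le:reg}, and we use $\lambda\log(z/\lambda)\le z$ with $z=g/\Lambda$. Otherwise we use $\log(1/\lambda)\le B$ when $\lambda>0$. By \eqref{eq:small}, the last term of \eqref{eq:ent} contributes $O(W/\Lambda)$.

Let $G(a,b)=\mu^x(\xi_v(a,b))$ be the mass of the disc with center $x_a$ whose boundary passes through $x_b$. Then $g\ge G(a,b)$ for all $b\in S$. For fixed $a$, the points $b$ with $G(a,b)\le z$ have mass at most $z$. For fixed $b$, the points $a$ with $G(a,b)\le z$ have mass at most $6z$. Indeed, if $v$ is archimedean, split the plane into six equal sectors at $x_b$. In each sector, the disc of the farthest such $a$ contains all the others. If $v$ is non-archimedean, no splitting is needed.

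Thus $\log(1/G(a,b))$ has expectation $O(1)$ given either $a$ or $b$. By (b), the first term on the right of \eqref{eq:ent} contributes $O(U\log\Lambda)$ on non-central discs.
\end{proof}

Define
\[ \mathcal K=\int\EE\big[\one_S(a)\one_S(b)(\psi_S(a,b)-\psi(a,b))\big]\,dS. \]

\begin{lemma}\label{le:master}
For $\eta\le\vartheta\le c$ we have $\gamma\,(W+T_\vartheta\log(1/\vartheta))=O(\mathcal K)$. Moreover, $0\le\mathcal K=O(W)$.
\end{lemma}
\begin{proof}
The measure $(\psi-\Psi(P))\pi$ has total mass zero. Integrating \eqref{eq:ext} and applying Lemma \ref{le:PF}, we get
\[ \mathcal K\ge\gamma\int\pi(S)\log(1/\pi(S))\,dS. \]
Since $\pi(S)\le2\mu(S)^2$, the logarithm is at least $1$ on small discs, and at least $\log(1/\vartheta)$ when $\mu(S)<\vartheta$. Now $\int_{S\text{ small}}\pi(S)\,dS\ge R-O(U)$, and Lemma \ref{le:U} gives $U=O(\eta W+\int_{\mu(S)<\eta}\pi(S)\,dS)$. As $\eta$ is small, $\gamma W=O(\mathcal K)$, and the first claim follows. By \eqref{eq:change} and Lemma \ref{le:cost}, we have $\mathcal K\le3\EE[\cost(F)]=O(W)$.
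\end{proof}

\section{Small sets: proof of Proposition \ref{prop:A}}\label{sec:A}
We work in Setting A. Let $F$ be a good class, so that $\lambda_F$ is $\eta$-diffuse. If $d_v(F)+\eps_v<t<-\eps_v$, then \eqref{eq:circle} gives $\lambda_F^x(t)\ge1/2$ or $\lambda_F^y(d_v(F)-t)\ge1/2$. By ($*$), the small discs with $\lambda_F(S)\ge1/2$ have measure at least $(R-2)/4$. On each of them $e_{\lambda_F}(S)\ge1/8$, by \eqref{eq:e}.

Averaging over the good classes and applying Lemma \ref{le:equi}, we get $R\le O(T)+2$. Since $1\le U=O(T)$, this gives $W=O(T)$. Lemma \ref{le:master} gives $\gamma BT=O(W)$, so $\gamma B=O(1)$. That is, $B^2=O(\log N_0)$, which is a contradiction when $C$ is large. \qed

\section{Shrinking a large set: proof of Proposition \ref{prop:B}}\label{sec:B}
We work in Setting B. Put
\[ \eta'=m^{-1/10},\qquad T'=T+W/L,\qquad T^*=\ell T'+T_{\eta'}. \]
We have $\gamma\ge C_2\ell/L$, $\gamma\log(1/\eta)=\Omega(C_2\ell)$, and $\gamma\log(1/\eta')=\Omega(C_2)$. Lemma \ref{le:master} thus gives
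\begin{equation}\label{eq:lower}
C_2T^*=O(\mathcal K)=O(W).
\end{equation}
We will prove that $\mathcal K=O(T^*)$, which is a contradiction when $C_2$ is large.

By \eqref{eq:lower} and Lemma \ref{le:U}, we may assume that $R\ge W/2$. Call a point $p$ \emph{regular} if $u(p)\le c'W$. Here $c'$ is a constant small enough that $R/2\le K(p,q)\le2R$ for all proper pairs of regular points. The irregular points have mass $O(T'/W)$.

\subsection{Heavy classes}
Let $\iota(F)$ be the proportion of irregular points in $F$. A good class is \emph{heavy} if its pin is regular and $c\,\phi(F)\ge1/L+2\iota(F)$. All other good classes are \emph{light}.

\begin{lemma}\label{le:heavy}
We have $\mathcal K\le3\EE[\one_{\rm light}\cen(F)]+O(T^*)$ and $\Pr[F\text{ is light}]\ge0.9$.
\end{lemma}
\begin{proof}
Let $F$ be heavy, with pin $a$. At most a proportion $c$ of its heavy pairs contain an irregular point. Among the other heavy pairs, let $\chi'(S)$ be the proportion that lie in $S$. The last term in \eqref{eq:change} is at most
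\[ \log(2c+\chi'(S))\le\tfrac12\log c+c^{-1/2}\chi'(S). \]
We use this bound on the small discs through $a$. The integral of $\lambda_F(S)$ over these discs is the average of $K(a,b)$ over $b\in F$, which is at least $R/3$. We claim that
\begin{equation}\label{eq:apex}
\EE\Big[\one_{\rm heavy}\int_{S\ni a\text{ small}}\chi'(S)\,dS\Big]\le6cR\Pr[F\text{ is heavy}]+O(T^*).
\end{equation}

To see this, distribute the probability of each heavy class uniformly over its heavy pairs of regular points. This gives a measure on triples $(a,b,b')$ in which each triple has mass at most $e^B/N$. There are at most $n^2e^B/m$ heavy pairs. By \eqref{eq:sizes}, the pairs $(b,b')$ of mass less than $\eta'^{-3}e^B/N$ have total mass at most $1/L$. They contribute $O(W/L)$.

For any other pair, the conditional law $\lambda$ of $a$ is supported on the bisector and is $\eta'$-diffuse. Using \eqref{eq:e} with $\vartheta=\eta'$, we get $\lambda(S)\le3c+e_\lambda(S)/c$ for every small disc. Integrate this over the small discs through $b$ and $b'$, which have measure at most $2R$. Averaging and applying Lemma \ref{le:equi} proves \eqref{eq:apex}.

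By Lemma \ref{le:cost}(a), every class has $\cen(F)\le R+O(u(a)+u(b))$. By part (c) of that lemma with $\Lambda=L$, the non-central discs cost $O(T^*)$ in total. Since $c$ is small, $3-\frac16\log(1/c)+6\sqrt c\le-100$. Altogether,
\[ 0\le\mathcal K\le3\EE[\one_{\rm light}\cen(F)]-100R\Pr[F\text{ is heavy}]+O(T^*). \]
This proves the first claim. By \eqref{eq:lower}, the first and last terms on the right sum to at most $4R$. Hence $\Pr[F\text{ is heavy}]\le0.04$, and the second claim follows from Lemma \ref{le:reg}.
\end{proof}

\subsection{The graph of bases}
Call an event \emph{negligible} if it has probability $O(T'/W)$. Since $U=O(T')$, a quantity of size $O(W+u(a)+u(b)+u(b'))$ has integral $O(T')$ over a negligible event.

\begin{lemma}\label{le:bases}
Consider the event that $F$ is light. After discarding a negligible part of it, which includes all triples with $b=b'$, the law of $(b,b')$ is a sum of pieces as in Lemma \ref{le:pieces}. Each piece has its own parameter $\rho\ge m^{-2}$, and its sets $Q_1,Q_2$ each consist of at least $n^{3/5}$ regular points. For every positive integer $D\le2L^2/\rho$, one of the following holds.
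\begin{enumerate}[label=(\Roman*),noitemsep]
\item One of $Q_1,Q_2$ lies on an irreducible curve of degree at most $D$ that is disjoint from the other.
\item Every curve of degree at most $D$ has mass at most $n^{-1/10}$ for both $\mu_1$ and $\mu_2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Discard the triples in which $b=b'$, one of the three points is irregular, or $(b,b')$ is heavy. These are negligible by the definition of a light class.

Greedily choose irreducible curves $\Gamma_1,\Gamma_2,\ldots$ of degrees $d_i\le m^3$, each containing at least $n^{2/3}$ points of $P$ that are not on the earlier curves. There are at most $n^{1/3}$ of them. Let $X_i$ be the set of points that lie on $\Gamma_i$ and on no other chosen curve. By B\'ezout's inequality, $n_i=|X_i|\ge n^{2/3}/2$, and at most $n^{0.7}$ points lie on two of the curves. Let $X_0$ be the set of points on none of the curves.

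Discard the triples in which $b$ or $b'$ lies on two of the curves. If $|X_0|<n^{0.9}$, also discard those in which $b$ or $b'$ lies in $X_0$. Finally, discard those in which $(b,b')\in X_i^2$ is symmetric for $\Gamma_i$. By Lemma \ref{le:refl}(b), the last event has probability $O(e^{-B/2}+1/n)$. All of these events are negligible.

The remaining pairs $(b,b')$ have mass between $e^{-B}/N$ and $me^{-B/2}/N$. Sort them into $O(L)$ groups, so that the masses in each group lie in a dyadic interval $(w/2,w]$. Apply Lemma \ref{le:pieces} to each group on each set $X_i\times X_j$. We use $\rho=\max\{m^{-2},3L^2/d_i\}$ when $i=j\ge1$, and $\rho=m^{-2}$ otherwise.

In one group, the remainders with $\rho=m^{-2}$ have total mass at most $m^{-2}wn^2=O(1/m)$. Now consider a remainder with $\rho=3L^2/d_i$. The bisector of each of its pairs contains at least $k=wNe^{B/2}/2$ points of $P$, and $k\le m\le\sqrt n$. There are $O(n^2/k^3)$ such bisectors, by Theorem \ref{th:ST} if $k\ge2$ and trivially otherwise. By Lemma \ref{le:refl}(a), the mass of this remainder is
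\[ O\Big(w\min\Big\{\frac{L^2n_i^2}{d_i},\frac{d_i^2n^2}{k^3}\Big\}\Big)=O\Big(\frac{wL^2n_i^{4/3}n^{2/3}}{k}\Big)=O\Big(L^2e^{-B/2}\frac{n_i}{n}\Big). \]
In the first step we took the geometric mean with exponents $2/3$ and $1/3$. Summing over $i$ and over the groups, we see that the remainders are negligible.

By \eqref{eq:sizes} we have $\rho^J\ge n^{-1/1000}$. Thus $|Q_1|,|Q_2|\ge n^{3/5}$, and any of these sets that lies in $X_0$ has at least $n^{0.89}$ points. Their points are regular by Lemma \ref{le:pieces}(iii). Suppose that the piece lies in $X_i\times X_j$, and note that $D\le m^3$. If one of $\Gamma_i,\Gamma_j$ is defined and has degree at most $D$, then $i\ne j$ by the choice of $\rho$, and (I) holds. Otherwise (II) holds, by B\'ezout's inequality and the maximality of the greedy choice.
\end{proof}

By \eqref{eq:sizes}, a uniform measure on at least $n^{3/5}$ points is $\eta$-diffuse. Lemmas \ref{le:pieces}(iii) and \ref{le:equi} therefore give
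\begin{equation}\label{eq:pieceEnergy}
\sum_{\nu'}\|\nu'\|\int(e_{\mu_1}(S)+e_{\mu_2}(S))\,dS=O(T).
\end{equation}

\subsection{Discs of moderate mass}
Let $\mathcal D(z)$ be the family of small discs with $\mu(S)\ge z$, and put $V(z)=\int_{\mathcal D(z)}\mu(S)^2\,dS$. For $z\ge\eta$ we have $V(z)=O(W)$.

\begin{lemma}\label{le:moderate}
We have $V(L^{-1001})=O(T')$.
\end{lemma}
\begin{proof}
Let $L^{-1020}\le z\le L^{-1001}$. Since $J=C_1\ell$ with $C_1$ large, $Y^{1-1/J}\le(1+c)Y+cz^2$ for all $0\le Y\le1$. For $S\in\mathcal D(z)$, every piece thus satisfies
\begin{equation}\label{eq:quasi}
\nu'(S\times S)\le\|\nu'\|\big((1+5c)\mu(S)^2+O(e_{\mu_1}(S)+e_{\mu_2}(S))\big).
\end{equation}
For $j=1,2$, put
\[ I_j(z)=\int_{\mathcal D(z)}\EE\big[\one_{\rm light}\one_S(a)\lambda_F(S)^j\big]\,dS. \]

\parag{An upper bound for $I_2$.}
Let $p_0=\Pr[F\text{ is light}]$, and let $\bar\mu$ be the law of $b$ on this event. Then $\bar\mu\le3\mu$ is $\eta$-diffuse, and
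\[ \EE\big[\one_{\rm light}(\lambda_F(S)-\mu(S))^2\big]=\Pr[F\text{ light},\ b,b'\in S]-2p_0\bar\mu(S)\mu(S)+p_0\mu(S)^2. \]
We integrate this over $\mathcal D(z)$. In the first term, the triples with $b=b'$ contribute $O(e^{-B/2}V(z)/z)=O(W/L)$, and the other discarded triples contribute $O(T')$. For the pieces we use \eqref{eq:quasi} and \eqref{eq:pieceEnergy}. In the second term we use $2\mu(S)|\bar\mu(S)-\mu(S)|\le c\mu(S)^2+e_{\bar\mu}(S)/c$ and Lemma \ref{le:equi}. The integral is thus at most $6cV(z)+O(T')$. Since $\Pr[a\in S]\le2c$ for a small disc, it follows that
\begin{equation}\label{eq:I2}
I_2(z)\le16cV(z)+O(T').
\end{equation}

\parag{A lower bound for $I_1$.}
By Lemma \ref{le:reg}, we have $\pi(S)\ge0.9\mu(S)^2$ on $\mathcal D(z)$. Restrict $\pi$ to the pairs $(a,b)$ whose class is not light. This measure has mass at most $0.1$. Decompose it by Lemma \ref{le:pieces} on $P\times P$, with $w=1/N$ and $\rho=m^{-2}$. The remainder is negligible, and \eqref{eq:pieceEnergy} and \eqref{eq:quasi} hold for these pieces as well. Subtracting their contribution gives
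\begin{equation}\label{eq:I1}
I_1(z)\ge V(z)/2-O(T').
\end{equation}

\parag{Comparing $I_1$ with $I_2$.}
Fix $a$, $F$, and $v$, and write $d=d_v(F)$. Call a level $t<-\eps_v$ \emph{marked} for $x$ if $\lambda_F^x(t)\ge1/2$ and $\mu^x(t)\ge z/100$, and similarly for $y$. By ($*$), the expected total measure of marked levels in light classes is at most $16I_2(z/100)$.

By Lemma \ref{le:cost}(b), the discs whose level $t$ fails $d+\eps_v<t<-2\eps_v$ contribute $O(U)$ to $I_1(z)$. Let $S\in\mathcal D(z)$ be any other $x$-disc through $a$, and let $t$ be its level. By \eqref{eq:circle}, one of the following holds.
\begin{itemize}[noitemsep]
\item The level $t+\eps_v$ is marked for $x$.
\item The level $d-t$ is marked for $y$.
\item At least half of $F$ lies in a $y$-disc with center $y_a$ and mass less than $z/100$.
\end{itemize}
For fixed $a$ and $v$, the classes of the third kind cover a set of mass at most $2z/100$. The $y$-discs are treated in the same way. The third case thus contributes at most $\frac{4z}{100}\int_{\mathcal D(z)}\mu(S)\,dS\le0.04V(z)$. We conclude that
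\[ I_1(z)\le32I_2(z/100)+0.04V(z)+O(U). \]

Combining this with \eqref{eq:I2} and \eqref{eq:I1}, and recalling that $c$ is small, we get $V(z)\le V(z/100)/2+O(T')$ whenever $z/100\ge L^{-1020}$. Iterating $\lceil2\ell\rceil$ times from $z=L^{-1001}$ proves the lemma.
\end{proof}

\subsection{Closeness in both coordinates}
A \emph{bidisc} $\Sigma$ is the intersection of a small $x$-disc and a small $y$-disc with the same place and level. At each level we use the product of the two measures $\omega$, and we integrate over levels and places as before. Let $\beta(p,q)$ be the measure of the bidiscs through $p$ and $q$. Then
\[ \beta(p,q)=\sum_vw_v\beta_v(p,q)+O(1),\qquad \beta_v(p,q)=\max\big\{0,\min\{-\xi_v(p,q),-\zeta_v(p,q)\}\big\}. \]
By \eqref{eq:small}, distinct points satisfy $\beta(p,q)=O(W+u(p)+u(q))$.

\begin{lemma}\label{le:det}
Let $D\ge1$ and $H=\binom{D+2}2$. Let $p_1,\ldots,p_H$ be regular points that impose independent conditions on polynomials of degree at most $D$. Let $Z_i\subset P$ be a set on which every such polynomial vanishes if it vanishes at $p_1,\ldots,p_{i-1}$. Then
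\[ \sum_{i=1}^H\int\one[p_i\in\Sigma,\ \Sigma\cap Z_i\ne\emptyset]\,d\Sigma=O(HDW). \]
\end{lemma}
\begin{proof}
Let $\Theta\in\KK^\times$ be the determinant whose $i$-th row lists the monomials of degree at most $D$ at $p_i$. Fix $v$. Translating the origin to $(o_v^x,o_v^y)$ does not change $\Theta$. Rescaling the coordinates by $r_v^x$ and $r_v^y$ divides $|\Theta|_v$ by $(r_v^xr_v^y)^{HD/3}$. The entries of row $i$ then have size at most $e^{Du_v(p_i)}$.

Let $t_{v,i}$ be the maximum of $\beta_v(p_i,q)$ over $q\in Z_i$, with $t_{v,i}=0$ if $Z_i$ is empty. If $t_{v,i}>0$, subtract from row $i$ the row of a maximizing point $q$. That row is a combination of earlier rows, so the determinant is unchanged. The new entries have size at most $\exp(O(Du_v(p_i))-t_{v,i})$. Therefore
\[ \log|\Theta|_v\le\frac{HD}3\log(r_v^xr_v^y)+\sum_i\big(O(Du_v(p_i))-t_{v,i}\big)+\eps_v\log H!. \]
The product formula gives $\sum_i\sum_vw_vt_{v,i}=O(HDW)$. The $i$-th integral in the statement is at most $\sum_vw_vt_{v,i}+1$.
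\end{proof}

\begin{lemma}\label{le:bi}
We have $\EE[\one_{\rm light}\one_{b\ne b'}\,\beta(b,b')]=O(T')$.
\end{lemma}
\begin{proof}
The discarded triples contribute $O(T')$. Fix a piece $\nu'$ from Lemma \ref{le:bases}, and write $Y(\Sigma)=\mu_1(\Sigma)\mu_2(\Sigma)$. We bound $\int\nu'(\Sigma\times\Sigma)\,d\Sigma$, considering only the bidiscs on which the integrand is positive.

\parag{Bidiscs with $Y\ge L^{-1000}$.}
Here $\nu'(\Sigma\times\Sigma)\le2\|\nu'\|Y(\Sigma)$. Fix the $x$-disc $S$ of $\Sigma$. Integrating $Y$ over the choice of the $y$-disc gives at most $\mu_1(S)\mu_2(S)$, and both factors are at least $L^{-1000}$. If $\mu(S)\ge L^{-1001}$, then this product is $O(\mu(S)^2+e_{\mu_1}(S)+e_{\mu_2}(S))$. Otherwise it is $O(e_{\mu_1}(S)+e_{\mu_2}(S))$, by \eqref{eq:e}. By Lemma \ref{le:moderate} and \eqref{eq:pieceEnergy}, these bidiscs contribute $O(T')$ over all pieces.

\parag{The remaining bidiscs.}
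Since $Y\ge n^{-2}$, these fall into $O(L)$ families $\mathcal B_t$, given by $e^{-t-1}<Y\le e^{-t}$ for integers $t\ge1000\ell-1$. Fix $t$, and put
\[ f=\min\{e^{(t+1)/J},1/\rho\},\qquad D=\lceil fL^2\rceil. \]
Then $D\le2L^2/\rho$ and $D\le e^{t/100}$. On $\mathcal B_t$ we have $\nu'(\Sigma\times\Sigma)\le f\|\nu'\|Y(\Sigma)$. It thus suffices to prove that
\begin{equation}\label{eq:scale}
\int_{\mathcal B_t}Y(\Sigma)\,d\Sigma=O(W/D),
\end{equation}
since the sum over $t$ then contributes $O(\|\nu'\|W/L)$.

Suppose that $\mu_j(\Sigma)\ge e^{-t/4}$ for some $j$. This mass is at least $n^{-1/2}$, so $\Sigma$ contains at least two points of $Q_j$. Moreover, $Y\le e^{-t/2}\mu_j(\Sigma)^2$. Distinct regular points have $\beta=O(W)$, so such bidiscs contribute $O(e^{-t/2}W)$. We may now remove them from $\mathcal B_t$ and assume that $\mu_1(\Sigma),\mu_2(\Sigma)\le D^{-4}$.

In case (I) of Lemma \ref{le:bases}, say that $Q_1$ lies on a curve of degree $d\le D$. Since $|Q_1|>d^2$, the set $Q_1$ imposes exactly $\binom{d+2}2-1$ independent conditions in degree $d$. Each $q\in Q_2$ imposes one more. By Lemma \ref{le:det}, the bidiscs through $q$ that meet $Q_1$ have measure $O(D^3W)$. Multiplying by $D^{-4}$ and averaging over $q$ gives \eqref{eq:scale}.

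In case (II), put $H=\binom{D+2}2$. Choose $p_1,\ldots,p_H$ independently, with law $\mu_2$ for $i\le H/2$ and law $\mu_1$ for $i>H/2$. Let
\[ Z=\sum_{i>H/2}\int\one\big[p_i\in\Sigma,\text{ and }p_j\in\Sigma\setminus\{p_i\}\text{ for some }j\le H/2\big]\,d\Sigma. \]
We always have $Z=O(H^2W)$. Outside an event of probability at most $Hn^{-1/10}$, the points impose independent conditions, and Lemma \ref{le:det} gives $Z=O(HDW)$. Since $D\le m^3$, the mean of $Z$ is $O(HDW)$.

Each $\Sigma\in\mathcal B_t$ contains a point of $Q_1$ and a different point of $Q_2$. Pairs of distinct points therefore make up at least half of $Y(\Sigma)$. Since also $\mu_2(\Sigma)\le1/H$, the mean of $Z$ is $\Omega(H^2\int_{\mathcal B_t}Y\,d\Sigma)$. Comparing the two bounds gives \eqref{eq:scale}.
\end{proof}

\subsection{Completing the proof}
For distinct $b,b'$ in a class with pin $a$, put
\[ \theta=\frac{x_{b'}-x_a}{x_b-x_a}=\frac{y_b-y_a}{y_{b'}-y_a},\qquad\text{so that}\qquad 1-\theta=\frac{x_b-x_{b'}}{x_b-x_a}=\frac{y_{b'}-y_b}{y_{b'}-y_a}. \]
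The second pair of identities shows that
\[ \log^+|1-\theta|_v^{-1}\le\beta_v(b,b')+O(u_v(a)+u_v(b)+u_v(b')). \]
Summing over $v$, we get $h(\theta)\le\beta(b,b')+O(u(a)+u(b)+u(b'))$.

The $x$-discs at $v$ that contain $a$ and $b$ but not $b'$ have measure at most $\log^+|\theta|_v+O(\eps_v)$. For $y$-discs the same holds with $1/\theta$. All such discs together thus have measure at most $2h(\theta)+O(1)$. By Lemma \ref{le:bi},
\[ \EE\Big[\one_{\rm light}\int_{S\ni a}\lambda_F(S)(1-\lambda_F(S))\,dS\Big]=O(T'). \]

For $0\le\lambda\le1$ we have $\lambda\log(1/\lambda)\le O(\ell)\lambda(1-\lambda)+1/L$. Together with Lemma \ref{le:cost}(a), this gives $\EE[\one_{\rm light}\cen(F)]=O(\ell T')$. Lemma \ref{le:heavy} now gives $\mathcal K=O(T^*)$. This contradicts \eqref{eq:lower} and proves Proposition \ref{prop:B}. \qed

\section{The pinned distances problem}\label{sec:main}
It remains to combine the two propositions. We restate the theorem.

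\begin{thmMain}
There is a constant $C$ with the following property. Let $P$ be a set of $n\ge3$ points in $\CC^2$, not all on one isotropic line and with at most $M$ on any isotropic line. Then some $p\in P$ satisfies
\[ |\Delta_p(P)|\ge n\exp\big(-C\sqrt{\log M}-C(\log\log n)^2\big). \]
\end{thmMain}
\begin{proof}
The set $P$ contains a proper pair, so we may assume that $n$ is large. If $p$ is not on an isotropic line, then $\Delta(p,\cdot)$ is injective on that line. We are thus done if some isotropic line contains at least $n/4$ points of $P$. Otherwise $N(P)\ge n^2/2$.

Put $L=2\log n$, $\ell=\log L$, and $B=C'(\sqrt{\log M}+\ell^2)$, where $C'$ is a large constant. Suppose that $|\Delta_a(P)|\le ne^{-2B}$ for every $a\in P$. Split the points on each circle with center $a$ into classes of size $\lfloor e^B\rfloor$ and at most one smaller class. For each pin, the smaller classes cover at most $ne^{-B}$ points. The resulting $B$-system has $\df(P)\le2$.

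Let $\delta$ and $C$ be the constants from the two propositions. Apply Proposition \ref{prop:B} repeatedly, as long as the current set $Q$ satisfies $\log N(Q)\ge C(\log M+\ell B)$. Each step at least halves $\log N(Q)$, so there are at most $2\ell$ steps. The defect therefore stays below $2+2C\ell^2\le\delta B$. We end with a set $Q$ such that
\[ \df(Q)\le\delta B\qquad\text{and}\qquad 0<\log N(Q)<C(\log M+\ell B). \]
When $C'$ is large we have $B\ge C\sqrt{\log N(Q)}$, which contradicts Proposition \ref{prop:A}. Hence some pin determines more than $ne^{-2B}$ distances.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BG06} E.~Bombieri and W.~Gubler, \emph{Heights in Diophantine Geometry}, Cambridge University Press, 2006.
\bibitem{BP89} E.~Bombieri and J.~Pila, The number of integral points on arcs and ovals, \emph{Duke Math. J.} 59 (1989), 337--357.
\bibitem{Erd46} P.~Erd\H os, On sets of distances of $n$ points, \emph{Amer. Math. Monthly} 53 (1946), 248--250.
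\bibitem{ES70} P.~Erd\H os and M.~Simonovits, Some extremal problems in graph theory, in \emph{Combinatorial Theory and its Applications I}, North-Holland, 1970, 377--390.
\bibitem{FRL06} C.~Favre and J.~Rivera-Letelier, \'Equidistribution quantitative des points de petite hauteur sur la droite projective, \emph{Math. Ann.} 335 (2006), 311--361.
\bibitem{GK15} L.~Guth and N.~H.~Katz, On the Erd\H os distinct distances problem in the plane, \emph{Ann. of Math.} 181 (2015), 155--190.
\bibitem{HB02} D.~R.~Heath-Brown, The density of rational points on curves and surfaces, \emph{Ann. of Math.} 155 (2002), 553--595.
\bibitem{HV09} H.~A.~Helfgott and A.~Venkatesh, How small must ill-distributed sets be?, in \emph{Analytic Number Theory}, Cambridge University Press, 2009, 224--234.
\bibitem{KT04} N.~H.~Katz and G.~Tardos, A new entropy inequality for the Erd\H os distance problem, \emph{Contemp. Math.} 342 (2004), 119--126.
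\bibitem{MPPRS} B.~Murphy, G.~Petridis, T.~Pham, M.~Rudnev, and S.~Stevens, On the pinned distances problem in positive characteristic, \emph{J. London Math. Soc.} 105 (2022), 469--499.
\bibitem{OAI} OpenAI, The weak pinned planar distance theorem, preprint, September 2026, \texttt{github.com/openai/math}.
\bibitem{PSTX} T.~Pham, C.-Y.~Shen, D.~T.~Tran, and B.~Xue, Distance conjectures via incidence theorems, arXiv:2610.01795.
\bibitem{SZ} A.~Sheffer and J.~Zahl, Distinct distances in the complex plane, arXiv:2006.08886.
\bibitem{ST01} J.~Solymosi and C.~D.~T\'oth, Distinct distances in the plane, \emph{Discrete Comput. Geom.} 25 (2001), 629--634.
\bibitem{Toth15} C.~D.~T\'oth, The Szemer\'edi--Trotter theorem in the complex plane, \emph{Combinatorica} 35 (2015), 95--126.
\bibitem{Zahl15} J.~Zahl, A Szemer\'edi--Trotter type theorem in $\RR^4$, \emph{Discrete Comput. Geom.} 54 (2015), 513--572.
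\end{thebibliography}
\end{document}
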